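\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\1}{\mathbf 1}
\newcommand{\Od}{\Omega^\delta}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
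\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\title[Spinor observables in arbitrary domains]{Holomorphic spinor observables\\ in arbitrary planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chelkak and Izyurov proved that the spinor observables of the critical Ising model converge in finitely connected domains. We prove convergence in every planar domain and for every double cover, including covers with infinitely many branchings. The lattice domains are required to have convergent Carath\'eodory metrics. This is automatic for approximations from inside, and no weaker condition on their shapes suffices. As a consequence, even spin correlations have conformally covariant scaling limits in every planar domain, and the energy density is given by analytic capacity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The critical Ising model and spinor observables}
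Let $\Od$ be a finite connected subgraph of $\delta\Z^2$. We put an Ising spin on each of its faces. A hole counts as one face, so the boundary conditions are monochromatic along each boundary component. At criticality, a configuration whose domain walls form the edge set $S$ has weight $x^{|S|}$, where $x=\sqrt2-1$.

Let $\varpi$ be the double cover of $\Od$ that branches around a set $\Gamma$ of faces. Chelkak and Izyurov \cite{CI} twisted Smirnov's fermionic observable \cite{Smi,CS} by the monodromy of $\varpi$. Their spinor observable, in the normalization used below, is
\begin{equation}\label{eq:obs}
F^\delta(a,z)=\frac{i\eta_a}{Z_\varpi}\sum_{S}x^{|S|}e^{-i\mathrm w(\gamma)/2}(-1)^{l(S)}s(z,\gamma).
\end{equation}
Here $S$ consists of loops and a path $\gamma$ from $a$ to $z$, and $\mathrm w(\gamma)$ is the winding of $\gamma$. The number $l(S)$ counts the loops that change sheet, and $s(z,\gamma)=\pm1$ records the sheet on which $\gamma$ ends. The constant $Z_\varpi$ is the same sum over configurations of loops only, and the unimodular constant $\eta_a$ depends on the direction of $a$.

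The main theorem of \cite{CI} says that, for a boundary source $a$, these observables converge after normalization when $\Od$ approximates a \emph{finitely connected} domain and has the same topology. Inner sources lead to the scaling limits of the energy density \cite{HS} and of spin correlations \cite{CHI15}. The most general domains were treated by Chelkak, Hongler and Izyurov \cite{CHI21}, who proved convergence of all correlations of primary fields in finitely connected domains with rough boundaries. Explicit formulae for these limits are given in \cite{BIVW}, and other lattices are treated in \cite{CIM,Ch}.

To our knowledge, all these results assume finite connectivity, and the method needs it. The primitive $\Im\int (F^\delta)^2dz$ is constant on each boundary component, and the Beurling estimate carries this condition to the limit along macroscopic components. If $\Omega$ is a disc minus a Cantor set, every inner component is a point, and this argument does not even tell whether the model feels the Cantor set.

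\subsection{Arbitrary domains and analytic capacity}
For a domain $\Omega\subset\C$, let
\[
c_\Omega(z):=\sup\{|\phi'(z)|:\ \phi:\Omega\to\D\text{ holomorphic}\}
\]
be its Carath\'eodory metric, that is, the analytic capacity of its complement as seen from $z$. Let $\varpi$ be a double cover of $\Omega$. We write $(\Od,\varpi^\delta)\to(\Omega,\varpi)$ if
\begin{itemize}
\item[(i)] for every domain $U\Subset\Omega$ and all small $\delta$, we have $U\subset\Od$ and $\varpi^\delta=\varpi$ over $U$;
\item[(ii)] $c_{\Od}(z)\to c_\Omega(z)$ for every $z\in\Omega$.
\end{itemize}
Here $\Od$ is viewed as a union of lattice cells. Condition (ii) holds in the setting of \cite{CI}, and it follows from (i) whenever $\Od\subset\Omega$; see Remark~\ref{rem:auto}. Thus every domain is approximated by the cells that it contains. Nothing is assumed about the number of holes of $\Od$, or about the branchings of $\varpi^\delta$ near $\partial\Omega$.

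\begin{mainthm}\label{thm:A}
Let $\Omega\subset\C$ be any domain and $\varpi$ any double cover of $\Omega$. There are conformally covariant kernels $L_\varpi$ and $S_\varpi$ such that the following holds whenever $(\Od,\varpi^\delta)\to(\Omega,\varpi)$.
\begin{enumerate}
\item If sources $a^\delta$ of a fixed direction tend to $a\in\Omega$, then, locally uniformly in $\Omega\setminus\{a\}$,
\[
\delta^{-1}F^\delta(a^\delta,\cdot)\to\tfrac1{2\pi}\bigl(i\eta_aS_\varpi(\cdot,a)-\overline{\eta}_aL_\varpi(\cdot,a)\bigr).
\]
\item If boundary sources $a^\delta$ tend to a boundary point $a$ and have simply connected neighborhoods as in Definition~\ref{def:tame}, then, locally uniformly in $\Omega$,
\[
\beta_a(\delta)F^\delta(a^\delta,\cdot)\to\tfrac1\pi L_\varpi(a,\cdot)\not\equiv0,
\]
with real factors $\beta_a(\delta)$ that do not depend on the covers.
\end{enumerate}
\end{mainthm}

Part (2) contains the main theorem of \cite{CI}. Write $\sigma(\Gamma^\delta)$ for the product of the spins around which $\varpi^\delta$ branches. Their number may tend to infinity.

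\begin{maincor}\label{cor:B}
Let $(\Od,\varpi^\delta)\to(\Omega,\varpi)$. Let $a^\delta,b^\delta$ be sources as in part (2), on the outer boundary and with disjoint neighborhoods. Then the expectations with Dobrushin and plus conditions on the outer boundary satisfy
\[
\pm\frac{\E_{a^\delta b^\delta}[\sigma(\Gamma^\delta)]}{\E_+[\sigma(\Gamma^\delta)]}\to\frac{L_\varpi(a,b)}{L_0(a,b)},
\]
where the subscript $0$ refers to the trivial cover. The sign is plus exactly when the minus arc lifts to a path joining the chosen lifts of $a^\delta$ and $b^\delta$. The limit is conformally invariant.
\end{maincor}

\begin{maincor}\label{cor:C}
Let $(\Od,\varpi^\delta)\to(\Omega,\varpi)$.
\begin{enumerate}
\item If adjacent faces $y,y'$ tend to $z\in\Omega$, then
\[
\frac{\E_+[\sigma_y\sigma_{y'}\sigma(\Gamma^\delta)]}{\E_+[\sigma(\Gamma^\delta)]}=\frac{\sqrt2}2+\frac\delta\pi S_\varpi(z,z)+o(\delta).
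\]
In particular, $\E_+[\sigma_y\sigma_{y'}]=\frac{\sqrt2}2+\frac\delta\pi c_\Omega(z)+o(\delta)$.
\item For even $n$ and distinct $z_1,\dots,z_n\in\Omega$, the quantities $\delta^{-n/8}\E_+[\sigma_{z_1}\cdots\sigma_{z_n}]$ converge. The limit depends only on $\Omega$ and the points, and it is conformally covariant with exponent $\frac18$.
\item Let $K\subset\D$ be compact, with $\D\setminus K$ connected. For the trivial cover, the limits in (1) and (2) are the same in $\D\setminus K$ as in $\D$ if and only if $K$ has zero analytic capacity.
\end{enumerate}
\end{maincor}

Carath\'eodory convergence of domains cannot replace (ii). In fact, any sequence of polygons that satisfies (i) but not (ii) violates Theorem~\ref{thm:A} for a suitable choice of meshes (Remark~\ref{rem:sharp}). We do not prove that (ii) is necessary for every prescribed choice of meshes.

The proof has two main ingredients. The first is the inequality
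\begin{equation}\label{eq:comparison}
\bigl|S^{U'}_\varpi(a,a)-S^{U}_\varpi(a,a)\bigr|\le c_{U'}(a)-c_U(a),\qquad a\in U'\Subset U,
\end{equation}
valid for all covers. It implies that the twisted kernels converge along exhaustions. For the trivial cover, this convergence is due to Smith \cite{Smith} and Suita \cite{Sui}. We derive \eqref{eq:comparison} from the theta function formulae of Fay and Hejhal \cite{Fay,Hej} and a variant of an argument of Regev and Stephens-Davidowitz \cite{RS}. The same tools, together with Hadamard variation, were recently used for the trivial cover by Sarkar \cite{Sar} to prove that analytic capacity is subadditive. The relation of Ising boundary conditions to Hardy spaces and Szeg\H o kernels appears in \cite{HP,BIVW}.

The second ingredient replaces the Beurling estimate. We multiply the weight of an edge lying $d$ lattice steps from the boundary by $\exp(-td^{-3})$. For large $t$, this damping dominates all discretization errors, and \eqref{eq:comparison} then identifies the limit, which does not depend on $t$. The observables are analytic in $t$ with bounds uniform in the domain, so convergence extends to $t=0$.

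\subsection{Organization of the paper}
Section~\ref{sec:not} sets up the notation. Section~\ref{sec:obs} describes the discrete and continuous spinors and states the convergence theorems. The limiting kernels are constructed in Section~\ref{sec:cont}. Inner sources are treated in Section~\ref{sec:proof}, and boundary sources and Corollary~\ref{cor:B} in Section~\ref{sec:bdry}. Corollary~\ref{cor:C} is proved in Section~\ref{sec:corr}.

\section{Notation and conventions}\label{sec:not}

\subsection{Graph notation}
A \emph{discrete domain} is a finite connected subgraph of $\delta\Z^2$. Each of its vertices $v$ carries four half-edges $h$, with directions $n_h\in\{\pm1,\pm i\}$ and endpoints $z_h=v+\frac\delta2n_h$. If $h$ is half of an edge of the graph, we call it \emph{inner} and denote the other half by $\bar h$. Otherwise $h$ is a \emph{boundary} half-edge.

The \emph{cell} of $v$ is the closed square of side $\delta$ centered at $v$. We identify $\Od$ with the open polygon obtained from the union of its cells by deleting the closed sides that meet boundary half-edges.

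A double cover is specified by the set $\Gamma$ of bounded faces around which it branches. We represent it by signs on the edges, whose product around a bounded face is $-1$ exactly for the faces in $\Gamma$. The centers of the $\delta\times\delta$ faces in $\Gamma$ are called \emph{branch points}.

A \emph{smooth domain} is a bounded domain whose boundary consists of finitely many disjoint $C^\infty$ Jordan curves. We denote the positively oriented unit tangent by $\tau$. The convergence (i)--(ii) will also be used for sequences of smooth domains.

\begin{rem}\label{rem:auto}
The metric $c_\Omega$ decreases as $\Omega$ grows, and it does not change when a discrete set is removed from $\Omega$. By normal families, (i) implies $\limsup c_{\Od}\le c_\Omega$. Hence (i) implies (ii) when $\Od\subset\Omega$.

Suppose instead that $\Od$ converges in the Carath\'eodory sense to a finitely connected $\Omega$ of the same topology. Apply successively the Riemann maps of the complements of the macroscopic complementary components. By Carath\'eodory's theorem, we may then assume that these components are bounded by analytic curves that converge uniformly. The extremal function for $c_\Omega(z)$ extends across the limit curves and across punctures, so it is bounded by $1+o(1)$ on $\Od$. This gives (ii); cf.~\cite{You}.
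\end{rem}

\subsection{Ising model notation}
We write $\E_+$ for the expectation when the outer face has spin $+1$. Under $\E_{ab}$, the outer boundary carries minus spins on the counterclockwise arc $(ab)$ and plus spins on the rest. In both cases the spins of the holes are random. Half-edges contribute $\frac12$ to $|S|$. By Griffiths' inequality, $Z_\varpi=Z_0\,\E_+[\sigma(\Gamma)]>0$.

\section{Spinor observables and their limits}\label{sec:obs}

\subsection{Discrete spinors}
Put $\eta_h:=(in_h)^{-1/2}$, with a fixed choice of signs. For a complex function $F$ on half-edges, write
\[
F(h)=\eta_h(X_h+iY_h),\qquad Q_h:=in_hF(h)^2=(X_h+iY_h)^2,\qquad X_h,Y_h\in\R .
\]
The function $F$ is \emph{s-holomorphic} at $v$ if, for half-edges $h,h'$ at $v$ with $n_{h'}=in_h$, the values $F(h)$ and $F(h')$ have the same projection on the line $(ie^{i\pi/4}n_h)^{-1/2}\R$. Expanding $F(h)$ in powers of $n_h$ shows that this is equivalent to
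\begin{equation}\label{eq:local}
F(h)=\alpha+\xi n_h+\tfrac i{\sqrt2}\,\overline\xi\,n_h^2\qquad\text{for some }\alpha=\alpha_v,\ \xi=\xi_v\in\C .
\end{equation}
For any four numbers $u_h=\sum_{j=0}^3u_jn_h^j$, squaring \eqref{eq:local} gives
\begin{equation}\label{eq:vertex}
\sum_{h\text{ at }v}u_hQ_h=-4\sqrt2\,u_0|\xi|^2+u_1\bigl(4i\xi^2-4\sqrt2\,\alpha\overline\xi\bigr)+8iu_2\alpha\xi+u_3\bigl(4i\alpha^2-2i\overline\xi{}^2\bigr).
\end{equation}
In particular,
\begin{equation}\label{eq:contr}
\sum_{h\text{ at }v}(Y_h^2-X_h^2)=4\sqrt2\,|\xi|^2,\qquad \sum_{h\text{ at }v}X_hY_h=0 .
\end{equation}
So $F$ is s-holomorphic at all vertices if and only if $X=AY$, where $A$ is a real antisymmetric contraction with one $4\times4$ block per vertex (cf.~\cite{Lis}). The off-diagonal entries of a block are $\pm x$, so its Pfaffian is nonzero. Polarizing \eqref{eq:contr}, we get for two s-holomorphic functions
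\begin{equation}\label{eq:pair}
\Im\sum_{h\text{ at }v}in_hF(h)\widetilde F(h)=0 .
\end{equation}

The condition that $F(h)$ equals $F(\bar h)$ times the sign of the edge reads $Y=JX$ on that edge, where $J_{h\bar h}=-J_{\bar hh}=\pm1$. All other entries of $J$ are set to zero. Then $Y_h=(JX)_h$ on a boundary half-edge is the boundary condition $F(h)\in\eta_h\R$ of \cite{CI}.

Let $\Lambda$ be a diagonal matrix with entries $\lambda_h=\lambda_{\bar h}\in[0,1]$, and with $\lambda_h=0$ on the boundary. For a real vector $s$, consider the system
\begin{equation}\label{eq:system}
X=AY,\qquad Y=\Lambda JX+s .
\end{equation}
By Lemma~\ref{lem:apriori} below, it has a unique solution. Thus $X=Gs$, where the matrix $G=(A^{-1}-\Lambda J)^{-1}$ is antisymmetric. We call the system \emph{undamped} where $\lambda_h=1$.

We define $F^\delta(a,\cdot)$ as the solution with $s=\1_a$ and with no damping on inner edges. For a boundary half-edge $a$, this is \eqref{eq:obs} by \cite[Theorem~3.3, Proposition~3.6]{CI}; for inner $a$, see \cite{HS,CCK}. The matrix $AJ$ is conjugate to the Kac--Ward transition matrix. Hence, by the Kac--Ward formula \cite{CCK},
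\begin{equation}\label{eq:KW}
\det(1-A\Lambda J)=Z_\varpi(\Lambda)^2,
\end{equation}
where $Z_\varpi(\Lambda)$ is $Z_\varpi$ computed with edge weights $x\lambda_h$.

We use two standard facts. First, homogeneous undamped solutions in a disc without branch points are discrete holomorphic. They obey the maximum principle and the $L^2$ mean value inequality, and bounded sequences of them have holomorphic subsequential limits \cite{CS}. Second, by \cite{HS} there is a full-plane solution $F_\C(a,\cdot)$ with $s=\1_a$ such that $F_\C(a,a)=i\eta_a\frac{2+\sqrt2}4$ and
\begin{equation}\label{eq:plane}
F_\C(a,h)\sim\frac{\delta\rho_a}{z_h-z_a}\quad\text{as }\frac{|z_h-z_a|}\delta\to\infty,\qquad\rho_a:=-\frac{\overline\eta_a}{2\pi}.
\end{equation}

\subsection{Continuous spinors and convergence results}
Let $U$ be a smooth domain with a double cover $\varpi$. We consider holomorphic spinors $f$ with $f\sqrt\tau\in\R$ on $\partial U$. Gluing $f\sqrt{dz}$ to its complex conjugate defines a spin bundle on the Schottky double of $U$. This bundle has no nonzero holomorphic sections, since the boundary condition gives $\int_{\partial U}|f|^2|dz|=\oint f^2dz=0$.

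By Riemann--Roch, for each $a$ and each $\rho\in\C$ there is a unique such spinor $f_{a,\rho}$ whose only singularity is a simple pole of residue $\rho$ at $a$. It is real-linear in $\rho$, and we write
\[
f_{a,\rho}(z)=\rho L(z,a)-i\overline\rho S(z,a),\qquad L=L^U_\varpi,\quad S=S^U_\varpi .
\]
For the trivial cover, $L$ and $S$ are $2\pi$ times the Garabedian and Szeg\H o kernels. Garabedian's theorem \cite{Gar} states that $S^U_0(a,a)=c_U(a)$.

\begin{lemma}\label{lem:basic}
Let $d_U=\dist(\cdot,\partial U)$. The following hold with an absolute constant $C$.
\begin{itemize}
\item[(a)] The kernel $L$ is antisymmetric, $S$ is Hermitian, and $L\sqrt\tau=i\overline{S\sqrt\tau}$ for $z\in\partial U$. Moreover, $\int_{\partial U}|f_{a,\rho}|^2|dz|=4\pi|\rho|^2S(a,a)$.
\item[(b)] We have $0<S(a,a)\le C/d_U(a)$ and
\[
|L(z,a)|+|S(z,a)|\le C|z-a|^{-1}+C(d_U(z)d_U(a))^{-1/2}.
\]
\item[(c)] If $g-f_{a,\rho}$ is a holomorphic spinor, continuous up to $\partial U$, then
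\[
|(g-f_{a,\rho})(z)|\le C\,d_U(z)^{-1/2}\,\|\Im(g\sqrt\tau)\|_{L^2(\partial U)} .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The boundary identity in (a) says that $f_{a,\rho}\sqrt\tau$ is real for all $\rho$. The symmetries follow by computing the real integral $\oint f_{a,\rho}f_{b,\rho'}dz$ by residues. In particular, $L(z,a)=(z-a)^{-1}+O(z-a)$, and the residue of $f_{a,\rho}^2$ gives the last identity.

For $|\rho|=1$, Cauchy's formula for $f_{a,\rho}^2$ yields
\[
|f_{a,\rho}(z)|^2\le\frac1{|z-a|^2}+\frac{2S(a,a)}{|z-a|}+\frac{2S(a,a)}{d_U(z)} .
\]
The mean of $f_{a,\rho}$ over the circle $|z-a|=\frac12d_U(a)$ has modulus $S(a,a)$. Hence $S(a,a)\le C/d_U(a)$, and (b) follows.

Finally, taking the imaginary part of $\oint(g-f_{a,\rho})f_{z,\rho'}$ gives
\[
2\pi\Re[\rho'(g-f_{a,\rho})(z)]=\int_{\partial U}\Im(g\sqrt\tau)\,f_{z,\rho'}\sqrt\tau\,|d\zeta| .
\]
Now (c) follows from (a), (b) and the Cauchy--Schwarz inequality.
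\end{proof}

\begin{theorem}\label{thm:cont}
For every $(\Omega,\varpi)$ there are kernels $L_\varpi,S_\varpi$ with the following property. If smooth domains satisfy $(U_n,\varpi_n)\to(\Omega,\varpi)$, then $L^{U_n}_{\varpi_n}-L_\varpi$ and $S^{U_n}_{\varpi_n}-S_\varpi$ tend to zero locally uniformly in $\Omega\times\Omega$.
\end{theorem}

The proof is in Section~\ref{sec:cont}. We keep the notation $f_{a,\rho}=\rho L_\varpi(\cdot,a)-i\overline\rho S_\varpi(\cdot,a)$ in $\Omega$. The theorem applies to smooth exhaustions, so the limiting kernels inherit conformal covariance. Under a conformal map $\phi$, they acquire the factors $\phi'(z)^{1/2}\phi'(a)^{1/2}$ and $\phi'(z)^{1/2}\overline{\phi'(a)}{}^{1/2}$, respectively.

\begin{theorem}\label{thm:bulk}
Let $(\Od,\varpi^\delta)\to(\Omega,\varpi)$, and let half-edges $a^\delta$ of a fixed direction tend to $a\in\Omega$. Then $\delta^{-1}F^\delta(a^\delta,\cdot)\to f_{a,\rho_a}$ locally uniformly in $\Omega\setminus\{a\}$. Moreover,
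\[
\delta^{-1}(F^\delta-F_\C)(a^\delta,z)\to f_{a,\rho_a}(z)-\frac{\rho_a}{z-a}\qquad\text{uniformly near }a .
\]
\end{theorem}

The proof is in Section~\ref{sec:proof}. For boundary sources we need the following notion.

\begin{definition}\label{def:tame}
Boundary half-edges $a^\delta$ of $\Od$ \emph{have simply connected neighborhoods} if there are simply connected discrete domains $D^\delta\subset\Od$, with no branch points in their closures, such that:
\begin{itemize}
\item $(D^\delta,a^\delta)$ converges, as in \cite[Theorem~3.13]{CI}, to a domain $D\subset\Omega$ with a boundary point $a$;
\item there are conformal maps $\varphi^\delta:\C_+\to D^\delta$ converging to a conformal map $\varphi:\C_+\to D$, with $\varphi^\delta(0)=z_{a^\delta}$ and $\varphi^\delta([-1,1])\subset\partial\Od$.
\end{itemize}
\end{definition}

No smoothness is required. In the setting of \cite{CI}, one obtains $D^\delta$ by cutting $\Od$ along a crosscut near $a$.

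\begin{theorem}\label{thm:bdry}
Let $(\Od,\varpi^\delta)\to(\Omega,\varpi)$, and let $a^\delta$ have simply connected neighborhoods. Then the limit
\[
L_\varpi(a,z):=\lim_{\zeta\to0}\varphi'(\zeta)^{1/2}L_\varpi(\varphi(\zeta),z)
\]
exists and is not identically zero. There are real $\beta_a(\delta)$, depending only on the neighborhoods, such that $\beta_a(\delta)F^\delta(a^\delta,\cdot)\to\frac1\pi L_\varpi(a,\cdot)$ locally uniformly in $\Omega$.

If $b^\delta$ have simply connected neighborhoods disjoint from those of $a^\delta$, then
\[
\delta\beta_a(\delta)\beta_b(\delta)\,\overline\eta_{b^\delta}F^\delta(a^\delta,b^\delta)\to\tfrac1\pi L_\varpi(a,b),
\]
where the value at $b$ is defined in the same way.
\end{theorem}

The proof is in Section~\ref{sec:bdry}. Together, Theorems~\ref{thm:cont}, \ref{thm:bulk} and~\ref{thm:bdry} give Theorem~\ref{thm:A}.

\section{Continuous spinors in arbitrary domains}\label{sec:cont}

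We begin with an infinitesimal form of \eqref{eq:comparison}. For a smooth domain $U$ and $a\in U$, put
\[
W_\varpi(z):=L(z,a)\,\partial_zS(z,a)-S(z,a)\,\partial_zL(z,a).
\]

\begin{lemma}\label{lem:theta}
If $U$ is multiply connected, then $W_0\ne0$ and $|W_\varpi|\le|W_0|$ everywhere on $\partial U$.
\end{lemma}

\begin{proof}
Let $\gamma_0,\dots,\gamma_k$ be the boundary curves, with $\gamma_0$ the outer one. Let $\omega=(\omega_1,\dots,\omega_k)$ be the harmonic measures of $\gamma_1,\dots,\gamma_k$. On the double, take as $A$-cycles the doubled arcs from $\gamma_0$ to $\gamma_j$, and as $B$-cycles the curves $\gamma_j$. The Abel map based on $\gamma_0$ is $\cA=\frac12(\omega+i\omega^*)$, where $\omega^*$ is the harmonic conjugate. The mirror image $\tilde z$ of $z$ satisfies $\cA(\tilde z)=-\overline{\cA(z)}$. The period matrix is $iT$, with $T$ real and positive definite. Put
\[
\theta(y)=\sum_{n\in\Z^k}e^{-\pi n\cdot Tn+2\pi in\cdot y}.
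\]
This function is positive on $i\R^k$ and, by Poisson summation, on $\R^k$.

Let $\kappa=(\kappa',\kappa'')$ be the half-integer characteristic of our spin bundle. As the bundle has no holomorphic sections, $\theta[\kappa](0)\ne0$. Let $\cE$ be the prime form. By \cite[Chapter~II and Corollary~2.19]{Fay}, the section with a single simple pole at $q$ is
\[
\cS(p,q)=\frac{\theta[\kappa](\cA(p)-\cA(q))}{\theta[\kappa](0)\,\cE(p,q)},
\]
and
\begin{equation}\label{eq:fay}
\det[\cS(p_j,q_l)]_{j,l=1}^2=\frac{\theta[\kappa]\bigl(\sum_j(\cA(p_j)-\cA(q_j))\bigr)}{\theta[\kappa](0)}\cdot\frac{\cE(p_1,p_2)\cE(q_2,q_1)}{\prod_{j,l}\cE(p_j,q_l)} .
\end{equation}
By Lemma~\ref{lem:basic}(a), $L(z,a)$ and $S(z,a)$ equal $\cS(z,a)$ and $\cS(z,\tilde a)$ up to unimodular constants.

\emph{The characteristic.} We recall why $\kappa'=0$ for all covers, and why $\kappa''=0$ for the trivial one. The function $\theta[\kappa]$ is real on $\R^k$, and $\theta[\kappa](\omega(z))\neq0$ in $U$ because $S(z,z)>0$. Its boundary values are $\theta[\kappa](0)$ on $\gamma_0$ and $(-1)^{2\kappa'_j}\theta[\kappa](0)$ on $\gamma_j$. Hence $\kappa'=0$, and $\theta[\kappa](y)=\theta(y+\kappa'')$.

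Now let $q\in\gamma_0$. By uniqueness, a constant multiple of $\cS(\cdot,q)$ is real on the boundary. For the trivial cover, it has an odd number of zeros on each $\gamma_j$, $j\ge1$, because $\sqrt\tau$ changes sign along $\gamma_j$. On the other hand, $\theta(\cA(p)-\cA(q)+\kappa'')$ is real for $p\in\gamma_j$, and its quasi-periodicity factor along $\gamma_j$ has sign $-(-1)^{2\kappa''_j}$. So $\kappa''=0$ for the trivial cover.

\emph{The inequality.} In \eqref{eq:fay}, take $q_1=a$, $q_2=\tilde a$, divide by $p_1-p_2$, and let $p_1,p_2\to z\in\partial U$. The argument $2\cA(z)-2i\Im\cA(a)$ equals $iy$ modulo $\Z^k$, for some $y\in\R^k$. Therefore $W_0(z)\neq0$ and
\begin{equation}\label{eq:ratio}
\frac{|W_\varpi(z)|}{|W_0(z)|}=\frac{|\theta(\kappa''+iy)|\,\theta(0)}{\theta(\kappa'')\,\theta(iy)} .
\end{equation}
Passing to the sum and the difference of the summation indices gives
\[
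\theta(p)\theta(q)=\sum_{c\in\{0,1\}^k}\Theta_c(p+q)\Theta_c(p-q),\qquad\Theta_c(p):=\sum_{n\in2\Z^k+c}e^{-\frac\pi2n\cdot Tn+\pi in\cdot p}.
\]
Since $\Theta_c(\overline p)=\overline{\Theta_c(p)}$, we obtain
\[
\theta(\kappa'')\theta(iy)=\sum_c|\Theta_c(\kappa''+iy)|^2\ge\Bigl|\sum_c\Theta_c(\kappa''+iy)^2\Bigr|=|\theta(\kappa''+iy)|\,\theta(0).
\]
This is the argument of \cite{RS} with one imaginary variable. It shows that \eqref{eq:ratio} is at most one.
\end{proof}

\begin{proposition}\label{prop:comp}
Inequality \eqref{eq:comparison} holds for all smooth domains $U'\Subset U$ and all double covers $\varpi$ of $U$.
\end{proposition}

\begin{proof}
\emph{Moving a boundary curve.} Let one boundary curve $z(t,\vartheta)$ move smoothly inwards. Thus $\partial_tz=V\partial_\vartheta z$, with $\nu:=\Im V>0$. The spinors $f_1=f_{a,1}$ and $f_2=f_{a,i}$ solve a uniquely solvable elliptic boundary value problem, so they depend smoothly on $t$ up to the boundary. Dots and primes will denote derivatives in $t$ and $\vartheta$.

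The functions $x_j=f_j\sqrt{z'}$ are real. Differentiating in $t$ gives
\[
\Im\bigl(\dot f_1\sqrt{z'}\bigr)=-\nu x_1'-\tfrac12\nu'x_1 .
\]
The spinor $\dot f_1$ is holomorphic, and $\dot f_1(a)=-i\dot S(a,a)$. Hence $\oint\dot f_1f_2\,dz=2\pi i\dot S(a,a)$. Taking imaginary parts and integrating by parts, we get
\[
\dot S(a,a)=\frac1{4\pi}\int\nu\,(x_1x_2'-x_1'x_2)\,d\vartheta,\qquad x_1x_2'-x_1'x_2=-2(z')^2W_\varpi .
\]
By Lemma~\ref{lem:theta}, the integrand for the trivial cover has constant sign and dominates the integrand for $\varpi$. Since $S_0(a,a)=c_U(a)$ increases, $|\dot S_\varpi(a,a)|\le\dot c_U(a)$. For simply connected $U$ this is trivial. Thus both quantities $c_U(a)\pm S^U_\varpi(a,a)$ are nondecreasing when a boundary curve sweeps out an annulus.

\emph{Changing the topology.} We pass from $U$ to $U'$ by cutting along the curves $\gamma$ of $\partial U'$, one at a time. Take a thin annulus in $U$ running parallel to $\gamma$, on the side opposite to $U'$. Remove from it a straight channel of width $\eps$ and round the corners. This gives a closed smooth Jordan domain $N_\eps$. Now perform four steps.
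\begin{enumerate}
\item Remove from $U$ a disc of radius $\eps$ lying inside $N_\eps$.
\item Let this hole grow until it equals $N_\eps$.
\item Close the channel in its middle by a smooth cap of length $O(\eps)$, and keep the component containing $a$.
\item Move the new boundary curve to $\gamma$.
\end{enumerate}
Steps (2) and (4) do not decrease $c_U(a)\pm S_\varpi^U(a,a)$. By Lemma~\ref{lem:basic}(c), step (1) changes these quantities by $O(\eps^{1/2})$.

For step (3), choose coordinates in which the channel contains the rectangle $\{|\Re z|<l,\ 0<\Im z<\eps\}$, with $l$ fixed. For either cover, $f=f_{a,\rho}$ is real on the lower side and imaginary on the upper side. By reflection, it extends to the strip $|\Re z|<l$ and satisfies $f(z+2i\eps)=-f(z)$. Lemma~\ref{lem:basic}(b) and the mean value property give $f=O(\eps^{-1/2})$ for $|\Re z|\le l/2$. The Fourier series of $f$ has no constant term, so $f=O(e^{-c/\eps})$ on the cap. By Lemma~\ref{lem:basic}(c), step (3) changes our quantities by $o(1)$. It remains to let $\eps\to0$.
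\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:cont}]
Write $L_n,S_n$ for the kernels of $(U_n,\varpi_n)$. By Lemma~\ref{lem:basic}(b) they form normal families. We must show that a subsequential limit $(L,S)$ depends only on $(\Omega,\varpi)$.

For smooth $U\Subset\Omega$, Proposition~\ref{prop:comp} and (ii) give
\[
|S(a,a)-S^U_\varpi(a,a)|\le c_U(a)-c_\Omega(a).
\]
The right-hand side tends to zero as $U\uparrow\Omega$. This determines $S$ on the diagonal. It then determines $S$ everywhere, because $S$ is holomorphic in $z$ and antiholomorphic in $a$.

To recover $L$ we insert two nearby branch points, much as Smith \cite{Smith} inserts a small disc. Fix a disc $B\Subset\Omega\setminus\{a\}$ with center $b$, and a small $r>0$. Remove from $U_n$ two discs of radius $\eps_n\to0$ centered at $b\pm r$, and let the cover also branch around both. By Lemma~\ref{lem:basic}(c), this changes $c_{U_n}$ by $o(1)$. So the new domains converge to $\Omega\setminus\{b\pm r\}$ with the corresponding cover. Let $\widetilde f=\rho\widetilde L-i\overline\rho\widetilde S$ be a subsequential limit of their spinors with pole at $a$. By the first part, $\widetilde S$ does not depend on the sequence.

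Near $p=b\pm r$, expand these spinors as $\sqrt i\sum_jc_j(z-p)^{j-1/2}$. The boundary condition reads $c_{-j}=\eps_n^{2j}\overline c_j$. In the limit, the coefficients with $j<0$ vanish and $c_0$ is real. Since $c_0$ is real for every $\rho$, it is determined by $\widetilde S$. Consequently
\[
\psi(z):=\widetilde f(z)\sqrt{(z-b)^2-r^2}
\]
is holomorphic in $B$, and the values $\psi(b\pm r)$ do not depend on the sequence.

By Lemma~\ref{lem:basic}(b) on $\partial B$, the function $\psi$ is bounded in $B$ uniformly in $r$. The values $\psi(b\pm r)$ lie on two orthogonal lines through the origin and differ by $O(r)$. So both are $O(r)$, and $\widetilde f=O(1)$ on the circle $|z-b|=2r$.

Now apply Lemma~\ref{lem:basic}(c) in $U_n\setminus\overline{B(b,2r)}$ to the old and to the new spinor. For $f=\rho L(\cdot,a)-i\overline\rho S(\cdot,a)$, this gives $\widetilde f-f=O(r^{1/2})$ on $\partial B$. Hence $\psi\to(z-b)f$ in $B$ as $r\to0$, and
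\[
f(b)=\lim_{r\to0}\frac{\psi(b+r)-\psi(b-r)}{2r}
\]
does not depend on the sequence.
\end{proof}

\section{Proof of the main convergence theorem}\label{sec:proof}

\subsection{A priori estimates}
For a solution $F$ of \eqref{eq:system}, put
\[
\cN:=\sum_h|s_h|\bigl(|F(h)|+|F(\bar h)|\bigr),
\]
where $F(\bar h):=0$ for boundary $h$. Note that $\sum_hs_h^2\le\cN$. Also put
\[
d(z):=1+\delta^{-1}\dist(z,\partial\Od).
\]

\begin{lemma}\label{lem:apriori}
There is an absolute constant $C$ such that, for every discrete domain, every cover, every $\Lambda$ and every set $E$ of vertices,
\begin{align}
\sum_{v\in E}\sum_{h\text{ at }v}|F(h)|^2&\le C|E|^{1/2}\cN,\label{eq:morrey}\\
\sum_hd(z_h)^{-5/2}|F(h)|^2&\le C\cN .\label{eq:hardy}
\end{align}
\end{lemma}

\begin{proof}
Rescale so that $\delta=1$. On an inner edge where $s$ vanishes, antisymmetry of $J$ gives
\begin{equation}\label{eq:edge}
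Q_h+Q_{\bar h}=(1-\lambda_h^2)(X_h^2+X_{\bar h}^2),\qquad|F(h)|^2-|F(\bar h)|^2=(1-\lambda_h^2)(X_h^2-X_{\bar h}^2).
\end{equation}
On a boundary half-edge where $s$ vanishes, $Q_h=X_h^2$. In general, these identities hold with errors of total size $O(\cN)$. Summing $Q_h$ first over edges and then over vertices, we get
\begin{equation}\label{eq:diss}
\sum_v|\xi_v|^2+\sum_h(1-\lambda_h^2)X_h^2\le C\cN .
\end{equation}
It follows that $|\sum_hu_hQ_h|\le C\|u\|_\infty\cN$ for every function $u$ on the unoriented edges of $\Z^2$.

Let $g=\overline\alpha^2/|\alpha|^2$ on $E\cap\{\alpha\ne0\}$, and $g=0$ elsewhere. Let $\phi$ be the convolution of $g$ with the potential kernel of $\Z^2$, so that $\frac14\sum_{v'\sim v}(\phi(v')-\phi(v))=g(v)$. Extend $\phi$ to the centers of lattice squares by averaging over the four corners. For an edge $(vv')$ with adjacent centers $y,y'$, set
\[
u:=\frac{\phi(v')-\phi(v)}{v'-v}+\frac{\phi(y')-\phi(y)}{y'-y}.
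\]
The gradient of the potential kernel is $O(1/(1+|v|))$, so $\|u\|_\infty\le C|E|^{1/2}$. In the notation of \eqref{eq:vertex} we have $u_3=g$, since the second term telescopes around a vertex. For affine $\phi$ the function $u$ is constant. Therefore $u_1$ and $u_2$ are combinations of second differences of $\phi$, and Plancherel's theorem gives $\|u_1\|_2+\|u_2\|_2\le C|E|^{1/2}$.

Summing \eqref{eq:vertex} over all vertices and using \eqref{eq:diss}, we obtain
\[
\sum_{v\in E}|\alpha_v|^2\le C|E|^{1/2}\bigl(\cN+\|\alpha\|_\infty\cN^{1/2}\bigr).
\]
Taking $E$ to be a single vertex shows that $\|\alpha\|^2_\infty\le C\cN$. This proves \eqref{eq:morrey}.

Next, extend $\psi(v):=|\alpha_v|$ by zero to $\Z^2$. Let $\mathcal B$ be the set of vertices carrying a boundary half-edge. On inner edges,
\[
\bigl||F(h)|-|F(\bar h)|\bigr|\le(1-\lambda_h)(|X_h|+|X_{\bar h}|)+|s_h|+|s_{\bar h}|,
\]
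and on the boundary $|F(h)|\le|X_h|+|s_h|$. So \eqref{eq:local} and \eqref{eq:diss} give
\[
\sum_{\Z^2}|\nabla\psi|^2+\sum_{\mathcal B}\psi^2\le C\cN .
\]
In a box of side $N\ge2$, the effective resistance between any two vertices is $O(\log N)$. Hence, for $v,b$ in the box,
\[
\psi(v)^2\le2\psi(b)^2+C\log N\sum_{\rm box}|\nabla\psi|^2 .
\]
Cover the vertices with $d\le N$ by boxes of side comparable to $N$ that meet $\mathcal B$ and have bounded overlap. This gives $\sum_{d\le N}\psi^2\le CN^2(\log N)\,\cN$. Multiplying by $N^{-5/2}$ and summing over dyadic $N$ proves \eqref{eq:hardy}.
\end{proof}

\begin{lemma}\label{lem:twopoint}
Let $F$ solve \eqref{eq:system} with $s=\1_a$. Suppose that $B(z_a,r)\subset\Od$, where $r\ge\delta/2$, and that this disc is undamped and free of branch points. Then, outside the disc, $F$ coincides with a solution of \eqref{eq:system} for which $\cN\le C\delta/r$. If $B(z_h,r')$ is another such disc, disjoint from the first, then $|F(h)|\le C\delta/\sqrt{rr'}$.
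\end{lemma}

\begin{proof}
Let $\chi$ be a real cutoff function on vertices that equals $1$ on $B(z_a,r/4)$, vanishes outside $B(z_a,r/2)$, and has increments $O(\delta/r)$. If $r<100\delta$, take $\chi=0$ instead. By \eqref{eq:plane}, $F-\chi F_\C(a,\cdot)$ solves \eqref{eq:system} with a source of size $O(\delta^2/r^2)$ supported on $O(r^2/\delta^2)$ half-edges. Cauchy--Schwarz and \eqref{eq:morrey} give
\[
\cN\le C\frac\delta r\Bigl(\frac r\delta\,\cN\Bigr)^{1/2},
\]
which is the first claim. The mean value inequality and \eqref{eq:morrey} then give $|F(h)|^2\le C(\delta/r')\cN$.
\end{proof}

\subsection{Damping near the boundary}
Let $M$ be the diagonal matrix with entries
\[
m_h:=d(z_h)^{-3}\,\1[d(z_h)\le\delta^{-1/2}].
\]
For $t\ge0$, let $\Lambda_t$ have entries $e^{-tm_h}$ on inner half-edges. Denote the corresponding matrix $G$ by $G_t$, and the solution with $s=\1_a$ by $F_t^\delta(a,\cdot)$. On any compact subset of $\Omega$ there is no damping once $\delta$ is small.

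Assume the hypotheses of Theorem~\ref{thm:bulk}. By Lemma~\ref{lem:twopoint}, the functions $\delta^{-1}F^\delta_t(a^\delta,\cdot)$ are locally bounded in $\Omega\setminus\{a\}$, uniformly in $t$. By the maximum principle, $\delta^{-1}(F^\delta_t-F_\C)(a^\delta,\cdot)$ is bounded near $a$. So, for fixed $t$, we may pass to a subsequence along which $\delta^{-1}F^\delta_t(a^\delta,\cdot)\to f$. The limit $f$ is a holomorphic spinor with a simple pole of residue $\rho_a$ at $a$.

Let $a\in U'\Subset U\Subset\Omega$ be smooth domains such that $U\setminus\overline{U'}$ is a union of annuli, one along each curve of $\partial U$. Define the compact set
\[
K^\delta:=\{z\in\Od\setminus U':\ \dist(z,\partial\Od)\ge\delta/4\}.
\]
A \emph{test function} is a function holomorphic in a neighborhood of $K^\delta$. Put $I(u):=\oint_{\partial U}uf^2dz$. The next proposition is a weak form of the boundary condition $f^2dz\ge0$.

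\begin{proposition}\label{prop:positive}
There is an absolute constant $t_0$ such that the following holds for $t\ge t_0$. Suppose that test functions $u^\delta$ are uniformly bounded on $K^\delta$, satisfy $\Re u^\delta\ge0$ there, and converge to $u$ near $\partial U$. Then $\Re I(u)\ge0$.
\end{proposition}

\begin{proof}
Write $F=\delta^{-1}F_t^\delta(a^\delta,\cdot)$, drop the superscript of $u^\delta$, and put
\[
w:=\Re u,\qquad r(z):=\min\{d(z),\ \delta^{-1}\dist(z,U')\}.
\]
Inner edges stay at distance at least $\delta/2$ from $\partial\Od$. So Harnack's inequality and Cauchy's estimates give, along the inner half-edges at a vertex $v\notin U$,
\begin{equation}\label{eq:harnack}
w\asymp w(v),\qquad\delta^j|u^{(j)}|\le C_j\,w(v)\,r(v)^{-j},\quad j\ge1 .
\end{equation}

Set $u_h=u(z_h)$ for inner $h$, and $u_h=u(v)$ for boundary $h$ at $v$. Let $w_h=\Re u_h$. For a large absolute constant $R$, set
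\[
p_h:=\frac\delta{\sqrt2}\Re\bigl(n_hu'(z_h)\bigr)\,\1[r(z_h)\ge R],\qquad\Pi_h:=\Re(u_hQ_h)+p_h|F(h)|^2 .
\]
Then $p_{\bar h}=-p_h$ and $|p_h|\le w_h/2$. We claim that, for $v\notin U$,
\begin{equation}\label{eq:vertexbound}
\sum_{h\text{ at }v}\Pi_h\le C_0\sum_{h\text{ at }v}w_h\,r(z_h)^{-3}\,Y_h^2
\end{equation}
with an absolute constant $C_0$. By \eqref{eq:contr}, it suffices to prove this with $|F(h)|^2$ in place of $Y_h^2$.

If $r(v)\le R+1$, we use that $u_h=u(v)+O(w)$ and that $\sum Q_h$ is real and nonpositive. The claim follows.

If $r=r(v)>R+1$, then \eqref{eq:harnack} gives
\begin{gather*}
u_j=\frac{(\delta/2)^j}{j!}u^{(j)}(v)+O(wr^{-4}),\qquad j=0,\dots,3,\\
p_h=\frac\delta{\sqrt2}\Re\Bigl(n_hu'(v)+\frac\delta2n_h^2u''(v)\Bigr)+O(wr^{-3}).
\end{gather*}
The real part of \eqref{eq:vertex} contains the term $-2\sqrt2\,\delta\Re(u'(v)\alpha\overline\xi)$. By \eqref{eq:local}, the sum $\sum p_h|F(h)|^2$ contains the same term with the opposite sign. After this cancellation,
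\[
\sum_{h\text{ at }v}\Pi_h=-4\sqrt2\,w|\xi|^2+w\cdot O\bigl(r^{-1}|\xi|^2+r^{-2}|\alpha||\xi|+r^{-3}|\alpha|^2\bigr).
\]
For large $R$, this is at most $Cwr^{-3}|\alpha|^2$, which proves \eqref{eq:vertexbound}.

Now sum over $v\notin U$ and group the terms by edges. On boundary half-edges, $Y_h=0$ and $\Pi_h\ge0$. On an inner edge with both ends outside $U$, \eqref{eq:edge} gives
\[
\Pi_h+\Pi_{\bar h}\ge\tfrac12w_h(e^{2tm_h}-1)(Y_h^2+Y_{\bar h}^2)\ge t\,m_hw_h(Y_h^2+Y_{\bar h}^2).
\]
The remaining half-edges lead to vertices of $U$. On them $m_h=0$, and $\delta\sum\Pi_h\to-\Re I(u)$. So, for $t\ge t_0:=C_0$,
\[
-\Re I(u)\le C\limsup_{\delta\to0}\ \delta\sum_{v\notin U}\sum_{h\text{ at }v}\bigl(r(z_h)^{-3}-m_h\bigr)|F(h)|^2 .
\]

Finally, $r^{-3}-m\le\delta^{1/4}d^{-5/2}+\delta^3\dist(\cdot,U')^{-3}$. By Lemma~\ref{lem:twopoint}, outside $U'$ the function $F$ agrees with a solution having $\cN=O(\delta^{-1})$. The first term therefore contributes $O(\delta^{1/4})$, by \eqref{eq:hardy}. The second contributes $O(\delta^2)$, by \eqref{eq:morrey} applied to discs of dyadic radii.
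\end{proof}

\subsection{Identification of the limit}
We now show that $f$ is close to an exact solution in a smooth subdomain of $\Od$, for some cover that may branch many times outside a compact set. This is why Theorem~\ref{thm:cont} is needed for arbitrary covers, even when $\varpi$ is trivial.

\begin{proposition}\label{prop:ident}
If $t\ge t_0$, then $f=f_{a,\rho_a}$.
\end{proposition}

\begin{proof}
\emph{Step 1: a positive measure.} Fix $\eps>0$. We claim that, for small $\delta$, every test function with $\Re u\ge0$ on $K^\delta$ satisfies
\begin{equation}\label{eq:pos}
\Re I(u)+\eps\int_{\partial U}\Re u\,|dz|\ge0 .
\end{equation}
By Proposition~\ref{prop:positive}, $\Re I$ vanishes on functions equal to an imaginary constant on each component of $\C\setminus U'$. Suppose that \eqref{eq:pos} fails for a sequence $u^\delta$. We may normalize so that $\int_{\partial U}\Re u^\delta|dz|=1$ and $\Im u^\delta$ vanishes at a point of each curve of $\partial U$. A subsequence then converges near $\partial U$ to a function $u$ with $\Re I(u)\le-\eps$. For $c>0$, the functions $u^\delta/(1+cu^\delta)$ are uniformly bounded and have nonnegative real part. So $\Re I(u/(1+cu))\ge0$. Letting $c\to0$ gives a contradiction.

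By \eqref{eq:pos} and the Hahn--Banach theorem, there is a positive measure $\nu$ on $K^\delta$ such that
\[
\int u\,d\mu=I(u)\quad\text{for all test functions }u,\qquad\text{where }\mu:=\nu-\eps|dz|_{\partial U}.
\]
Let $f^2_{\rm sing}$ be the principal part of $f^2$ at $a$, and put
\[
q_0(z):=f^2_{\rm sing}(z)+\frac1{2\pi i}\int\frac{d\mu(\zeta)}{\zeta-z}.
\]
Taking $u(\zeta)=1/(\zeta-z)$, we see that $q_0=f^2$ in $U'$ and $q_0=0$ outside $K^\delta\cup U'$.

\emph{Step 2: a meromorphic differential.} Choose a smooth domain $W$ with $K^\delta\cup U'\subset W\Subset\Od$, and let $g_W$ be its Green function. The kernel $\cP_\zeta(z):=\frac1{\pi i}\partial_zg_W(z,\zeta)$ differs from $\frac1{2\pi i(\zeta-z)}$ by a holomorphic function bounded by $1/\dist(z,\partial W)$. On $\partial W$, the form $-\cP_\zeta\,dz$ is the harmonic measure seen from $\zeta$. Let $\nu'$ be a finitely supported positive measure on $K^\delta$, and put
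\[
q:=q_0+\int\cP_\zeta\,d(\nu'-\nu)(\zeta)+\eps\int_{\partial U}\cP_\zeta\,|d\zeta|-C_1\eps\,\cP_a .
\]
The Cauchy transforms of $\mu$ cancel, so $q$ is meromorphic in $W$. At $a$ it has the leading term $\rho_a^2(z-a)^{-2}$. Its other poles are the atoms of $\nu'$, and they are simple with residues in $i\R_+$.

By Harnack's inequality, we can choose $C_1$, independently of $\eps$ and $\delta$, so that the last two terms together give a strictly positive form on $\partial W$. Then choose $\nu'$ weakly so close to $\nu$ that $q\,dz>0$ on $\partial W$. We can also arrange that $(z-a)^2(q-f^2)=O(\eps)$ on any prescribed compact subset of $U'$, with a constant independent of $\eps$ and $\delta$.

\emph{Step 3: exact solutions.} Remove from $W$ discs of a small radius $r$ around the atoms of $\nu'$ and around the finitely many zeros of $q$. In the resulting smooth domain, $\sqrt q$ is a spinor for some double cover. The quantity $\Im(\sqrt q\sqrt\tau)$ vanishes on $\partial W$. It is $O(r^{1/2})$ on the small circles; around the atoms, this uses that the residues lie in $i\R_+$. By Lemma~\ref{lem:basic}(c), the exact solution with residue $\rho_a$ in this domain tends to $\sqrt q$ as $r\to0$.

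Let $\Omega_*$ be $\Omega$ with the zeros of $f$ removed, and let $V_n\ni a$ be a smooth exhaustion of $\Omega_*$. For each $n$, carry out the construction with $U'\Supset V_n$. Take $\eps$ so small that $q/f^2$ is close to $1$ on $\overline V_n$, then take $\delta_n\to0$ small enough, and finally take $r$ small. Over $V_n$, the cover of $\sqrt q$ then equals $\varpi$. We obtain smooth domains $V_n\subset U_n\subset\Omega^{\delta_n}$, with covers $\varpi_n$, whose exact solutions converge to $f$ in $\Omega_*$.

Since $c_{\Omega^{\delta_n}}\le c_{U_n}\le c_{V_n}$ and $c_{\Omega_*}=c_\Omega$, condition (ii) shows that $(U_n,\varpi_n)\to(\Omega_*,\varpi)$. A smooth exhaustion of $\Omega$ also converges to $(\Omega_*,\varpi)$. By Theorem~\ref{thm:cont}, the two limits agree.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:bulk}]
Apply \eqref{eq:hardy} with $s=M^{1/2}y$. This gives $\|M^{1/2}F\|_2^2\le C\cN\le C\|y\|_2\|M^{1/2}F\|_2$. Hence, with an absolute constant,
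\[
\|M^{1/2}G_tM^{1/2}\|\le C\qquad\text{for all }t\ge0 .
\]
Let half-edges $h^\delta$ of a fixed direction tend to $z\in\Omega\setminus\{a\}$. By Lemma~\ref{lem:twopoint} and \eqref{eq:hardy}, the vectors $M^{1/2}G_t\1_{a^\delta}$ and $M^{1/2}G_t\1_{h^\delta}$ have norms $O(\delta^{1/2})$, uniformly in $t\ge0$.

For complex $\zeta$ with $|\zeta|\le1$, we can write $(\Lambda_{t+\zeta}-\Lambda_t)J=M^{1/2}B_\zeta M^{1/2}$ with $\|B_\zeta\|\le2|\zeta|$. For $|\zeta|$ below an absolute constant, it follows that
\[
G_{t+\zeta}=G_t+G_tM^{1/2}B_\zeta\bigl(1-M^{1/2}G_tM^{1/2}B_\zeta\bigr)^{-1}M^{1/2}G_t .
\]
Since $G_t$ is antisymmetric, the functions $t\mapsto\delta^{-1}G_t(h^\delta,a^\delta)$ are holomorphic and uniformly bounded in a fixed complex neighborhood of $[0,\infty)$. By Proposition~\ref{prop:ident}, for $t\ge t_0$ they converge to the constant $\Re(\overline\eta_hf_{a,\rho_a}(z))$. By Vitali's theorem, they converge to the same constant at $t=0$.

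The numbers $X_h$ and $X_{\bar h}$ determine $F(h)$. So every subsequential limit at $t=0$ equals $f_{a,\rho_a}$. The statement near $a$ follows from the maximum principle.
\end{proof}

\section{Sources on the boundary}\label{sec:bdry}

\begin{proof}[\bf Proof of Theorem~\ref{thm:bdry}]
A hat will denote the pullback of a spinor by $\varphi$ or $\varphi^\delta$, as in $\widehat f=(f\circ\varphi)\sqrt{\varphi'}$.

\emph{Boundary values of the kernels.} Remove from $\Od$ discs of radius $\delta/4$ around the branch points. The resulting domain is conformally equivalent to a smooth one. Its continuous kernels $L^\delta,S^\delta$ converge to $L_\varpi,S_\varpi$, by Theorem~\ref{thm:cont} applied to smooth subdomains that almost exhaust it.

By reflection, $\varphi^\delta$ extends to a chart of the Schottky double, defined on $\mathcal O:=\C\setminus\{\zeta\in\R:|\zeta|\ge1\}$. In this chart, $\widehat L^\delta(\zeta,\zeta')-(\zeta-\zeta')^{-1}$ extends holomorphically to $\mathcal O^2$. It is bounded there by $C|\Im\zeta\,\Im\zeta'|^{-1/2}$. Away from the diagonal this follows from Lemma~\ref{lem:basic}(a),(b) and Koebe's theorem, and near the diagonal from the maximum principle. The bound is locally integrable, so these functions converge locally uniformly in $\mathcal O^2$.

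The same argument applies when the second variable lies in the bulk or in the chart of $b$. Thus $L_\varpi(a,z)$ and $L_\varpi(a,b)$ exist. The spinor $L_\varpi(a,\cdot)$ has a pole at $a$, so it is not identically zero. The pullbacks $\widehat f_{z,\rho}$ are holomorphic and real on $(-1,1)$, and
\begin{equation}\label{eq:bv}
\widehat f_{z,\rho}(0)=2\Re\bigl(\rho L_\varpi(a,z)\bigr).
\end{equation}
By Lemma~\ref{lem:basic}(a), the pullback of $L_\varpi(a,\cdot)$ to the chart of $b$ is also real on $(-1,1)$.

\emph{A boundary Cauchy formula.} We use the simply connected case of \cite[Theorem~3.13]{CI}. Let $\Phi^\delta$ be the observable in $D^\delta$ with source $a^\delta$, multiplied by a real factor $-\beta_a(\delta)$. We choose this factor so that $\Phi^\delta\to\Phi$, where $\widehat\Phi(\zeta)=1/(\pi\zeta)$. Away from $a$, the primitives $\Im\int(\Phi^\delta)^2dz$ are $O(\dist(\cdot,\partial D^\delta)^p)$ for some $p>0$; see \cite[Lemma~4.4 and the proof of Lemma~4.6]{CI}. By \cite[Theorem~3.12]{CS}, it follows that away from $a$
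\begin{equation}\label{eq:Phi}
|\Phi^\delta|\le C\dist(\cdot,\partial D^\delta)^{(p-1)/2}.
\end{equation}

Take a small $r>0$ such that $\varphi$ has finite angular limits at $\pm r$, and take $\eps\ll r$. Join the points $\varphi(\pm r+i\eps)$ by the image of a circular arc centered at $0$. Continue this arc by straight segments to the nearest points of $\partial D^\delta$. By Beurling's estimate, for small $\eps$ the preimages of these segments stay close to $\pm r$. Let $\ell^\delta$ be a path along sides of cells that approximates the resulting crosscut within $O(\delta)$. Along a subsequence, $\ell^\delta$ converges to a crosscut $\ell$ of $D$.

Let $F$ be a homogeneous undamped solution in the region between $\ell^\delta$ and $a^\delta$. Sum \eqref{eq:pair} for $F$ and $\Phi^\delta$ over this region. Inner edges cancel, and boundary half-edges other than $a^\delta$ contribute zero. We get
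\begin{equation}\label{eq:cauchy}
\beta_a(\delta)\,\overline\eta_{a^\delta}F(a^\delta)=\Im\sum_{h}in_hF(h)\Phi^\delta(h),
\end{equation}
where $h$ runs over the half-edges leaving the region through $\ell^\delta$.

Suppose that $F\to f$ in the bulk, that $|F|\le C\dist(\cdot,\partial D^\delta)^{-1/2}$ on $\ell^\delta$, and that $\widehat f$ is holomorphic and real on $(-1,1)$. By \eqref{eq:Phi}, dominated convergence applies, and
\begin{equation}\label{eq:limit}
\delta\beta_a(\delta)\,\overline\eta_{a^\delta}F(a^\delta)\to\Im\int_{\varphi^{-1}(\ell)}\frac{\widehat f(\zeta)}{\pi\zeta}\,d\zeta=\widehat f(0).
\end{equation}

\emph{Conclusion.} Let $h^\delta\to z\in\Omega$, with a fixed direction. Choose $r$ so small that $\ell$ separates $a$ from $z$. By Theorem~\ref{thm:bulk} and Lemma~\ref{lem:twopoint}, \eqref{eq:limit} applies to $F=\delta^{-1}F^\delta(h^\delta,\cdot)$. Using antisymmetry of $G$ and \eqref{eq:bv}, we find
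\[
\beta_a(\delta)G(h^\delta,a^\delta)\to-\widehat f_{z,\rho_h}(0)=\tfrac1\pi\Re\bigl(\overline\eta_hL_\varpi(a,z)\bigr).
\]
This proves that $\beta_a(\delta)F^\delta(a^\delta,\cdot)\to\frac1\pi L_\varpi(a,\cdot)$.

Now let $h$ be an inner half-edge of the neighborhood $D^\delta_b$ of $b^\delta$. Apply \eqref{eq:cauchy} to $F^\delta(h,\cdot)$, and use Lemma~\ref{lem:twopoint} and \eqref{eq:Phi}. This gives
\[
|\beta_a(\delta)G(h,a^\delta)|\le C\dist(z_h,\partial D_b^\delta)^{-1/2}.
\]
So \eqref{eq:limit} applies at $b$ to $F=\beta_a(\delta)F^\delta(a^\delta,\cdot)$, which proves the last claim.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:B}]
By \cite[Proposition~3.6, Remark~3.7]{CI}, the signed ratio of expectations is the ratio of the values $F^\delta(a^\delta,b^\delta)$ for $\varpi^\delta$ and for the trivial cover. The normalizing factors in Theorem~\ref{thm:bdry} cancel, and so do the conformal factors.

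It remains to check that $L_0(a,b)\ne0$. Let the double of $\Od$ have genus $k$. The section $L_0^\delta(a^\delta,\cdot)$ has exactly $k$ zeros on the double. By the proof of Lemma~\ref{lem:theta}, there is one on each inner boundary component. So there are none in the chart of $b$, and Hurwitz's theorem gives $L_0(a,b)\ne0$.
\end{proof}

\section{Energy and spin correlations}\label{sec:corr}

\begin{proof}[\bf Proof of Corollary~\ref{cor:C}]
(1) Let $a$ be a half of the edge separating $y$ and $y'$. For $F^\delta(a,\cdot)$ we have $X_a=0$. Differentiating \eqref{eq:KW} in the weight of this edge gives $Y_a=1-\partial_{\lambda_a}\log Z_\varpi$. Therefore
\[
F^\delta(a,a)=\frac{i\eta_a}2\Bigl(1+\frac{\E_+[\sigma_y\sigma_{y'}\sigma(\Gamma^\delta)]}{\E_+[\sigma(\Gamma^\delta)]}\Bigr).
\]
By Theorem~\ref{thm:bulk}, the left-hand side is $i\eta_a\bigl(\frac{2+\sqrt2}4+\frac\delta{2\pi}S_\varpi(z,z)\bigr)+o(\delta)$. For the trivial cover, $S_0(z,z)=\lim_{U\uparrow\Omega}c_U(z)=c_\Omega(z)$.

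\smallskip
(2) Join the points $z_j$ in pairs by paths in a domain $N\Subset\Omega$. Let $\cK=A^{-1}-J$ for the trivial cover. Let $\cK+V$ be the same matrix with the signs of the edges crossing these paths reversed. By \eqref{eq:KW},
\[
\E_+[\sigma_{z_1}\cdots\sigma_{z_n}]^2=\det(1+VG).
\]

We compare $\Od$ with the inner discretization $U^\delta$ of a large smooth domain $U\Subset\Omega$. Fix smooth cutoffs $\chi$ and $\chi_1$. The first is supported in $N$ and equals $1$ near the paths. The second is compactly supported in $\Omega$ and equals $1$ near $\overline N$. Put $R=G_{\Od}-G_{U^\delta}$. By Theorems~\ref{thm:cont} and~\ref{thm:bulk}, for small $\delta$ the entries of $R$ near the support of $\chi_1$ are at most $\eps_U\delta$, where $\eps_U\to0$ as $U\uparrow\Omega$.

From now on $\cK$ and $G$ refer to $U^\delta$, we put $G'=(\cK+V)^{-1}$, and constants do not depend on $U$. We have $(1+VG)^{-1}V=\cK(G-G')\cK$, and this matrix is supported near the paths. Also, $\cK R=0$ and $R\cK=0$ away from $\partial U^\delta$. So the squared ratio of the correlations in $\Od$ and $U^\delta$ equals
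\begin{equation}\label{eq:det}
\det\bigl(1+\cK(G-G')\cK\,\chi R\chi\bigr)=\det\bigl(1+(G-G')[\cK,\chi]\,R\,[\chi,\cK]\bigr).
\end{equation}
The commutators are supported in $N$ and have norm $O(\delta)$. By \eqref{eq:morrey}, $\|\1_N(G-G')\1_N\|=O(\delta^{-1})$.

To bound the trace norm of $\1_NR\1_N$, let $N_1$ be the support of $[\cK,\chi_1]$, and write
\[
\1_NR\1_N=(\1_NG\1_{N_1})\cdot([\cK,\chi_1]R\1_N).
\]
The first factor has entries $O(\delta)$ by Lemma~\ref{lem:twopoint}. So the two factors have Hilbert--Schmidt norms $O(\delta^{-1})$ and $O(\eps_U)$, respectively. Hence the matrix added to the identity in \eqref{eq:det}, restricted to $N$, has trace norm $O(\eps_U)$. The determinant is therefore $1+O(\eps_U)$.

By \cite[Theorem~1.1]{CHI21}, the correlations in $U^\delta$, multiplied by $\delta^{-n/8}$, converge to a conformally covariant limit $\langle\sigma_{z_1}\cdots\sigma_{z_n}\rangle_U$. It follows that the limit in $\Od$ exists and equals $\lim_{U\uparrow\Omega}\langle\sigma_{z_1}\cdots\sigma_{z_n}\rangle_U$. This expression is conformally covariant.

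\smallskip
(3) If $K$ has zero analytic capacity, it is removable for bounded holomorphic functions, so $c_{\D\setminus K}=c_\D$. Discretizations of $\D$ then satisfy (i) and (ii) for $\Omega=\D\setminus K$ as well. Hence the limits coincide.

Conversely, let $K$ have positive analytic capacity. After a M\"obius map we may assume $0\notin K$. There is a bounded holomorphic function $g$ on $\widehat\C\setminus K$ with $g(\infty)=0$ and $g(0)=1$. The function $\widetilde g(z)=g(z)-\overline{g(1/\overline z)}$ is bounded in $\D\setminus K$ and imaginary on $\partial\D$. For small $\eps>0$, the function $ze^{\eps\widetilde g(z)}$ has modulus less than $1$ near $K$, and so it maps $\D\setminus K$ into $\D$. Thus $c_{\D\setminus K}(0)\ge e^\eps>c_\D(0)$, and the energy densities differ.
\end{proof}

\begin{rem}\label{rem:sharp}
Let lattice polygons $\Omega_n$ satisfy (i) for the trivial cover, and suppose that $c_{\Omega_n}(z)\not\to c_\Omega(z)$ for some $z$. Divide each cell of $\Omega_n$ into $N_n^2$ cells, with $N_n$ odd. By Corollary~\ref{cor:C}(1) for the fixed domain $\Omega_n$, we can take $N_n$ so large that the rescaled energy density at $z$ is within $1/n$ of $c_{\Omega_n}(z)/\pi$. The conclusion of Theorem~\ref{thm:A}(1) then fails for these discrete domains. So, given (i), condition (ii) is the weakest condition on the shapes under which the theorem holds for all meshes.

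For example, remove from $B(0,2)$ a family of $n$ holes of diameter $n^{-2}$, equally spaced on the unit circle. These domains converge to $\D$ in the Carath\'eodory sense. By Lemma~\ref{lem:basic}(c), their Carath\'eodory metrics converge to that of $B(0,2)$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BIVW} B.~Bayraktaroglu, K.~Izyurov, T.~Virtanen and C.~Webb, \emph{Bosonization of primary fields for the critical Ising model on multiply connected planar domains}, arXiv:2312.02960.

\bibitem{Ch} D.~Chelkak, \emph{Ising model and s-embeddings of planar graphs}, arXiv:2006.14559.

\bibitem{CCK} D.~Chelkak, D.~Cimasoni and A.~Kassel, \emph{Revisiting the combinatorics of the 2D Ising model}, Ann. Inst. Henri Poincar\'e D \textbf{4} (2017).

\bibitem{CHI15} D.~Chelkak, C.~Hongler and K.~Izyurov, \emph{Conformal invariance of spin correlations in the planar Ising model}, Ann. of Math. \textbf{181} (2015).

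\bibitem{CHI21} D.~Chelkak, C.~Hongler and K.~Izyurov, \emph{Correlations of primary fields in the critical Ising model}, arXiv:2103.10263.

\bibitem{CI} D.~Chelkak and K.~Izyurov, \emph{Holomorphic spinor observables in the critical Ising model}, Comm. Math. Phys. \textbf{322} (2013); arXiv:1105.5709.

\bibitem{CIM} D.~Chelkak, K.~Izyurov and R.~Mahfouf, \emph{Universality of spin correlations in the Ising model on isoradial graphs}, Ann. Probab. \textbf{51} (2023).

\bibitem{CS} D.~Chelkak and S.~Smirnov, \emph{Universality in the 2D Ising model and conformal invariance of fermionic observables}, Invent. Math. \textbf{189} (2012).

\bibitem{Fay} J.~D.~Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. \textbf{352}, Springer, 1973.

\bibitem{Gar} P.~R.~Garabedian, \emph{Schwarz's lemma and the Szeg\H o kernel function}, Trans. Amer. Math. Soc. \textbf{67} (1949).

\bibitem{Hej} D.~A.~Hejhal, \emph{Theta functions, kernel functions, and Abelian integrals}, Mem. Amer. Math. Soc. \textbf{129} (1972).

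\bibitem{HP} C.~Hongler and D.~H.~Phong, \emph{Hardy spaces and boundary conditions from the Ising model}, Math. Z. \textbf{274} (2013).

\bibitem{HS} C.~Hongler and S.~Smirnov, \emph{The energy density in the planar Ising model}, Acta Math. \textbf{211} (2013).

\bibitem{Lis} M.~Lis, \emph{Phase transition free regions in the Ising model via the Kac--Ward operator}, Comm. Math. Phys. \textbf{331} (2014).

\bibitem{RS} O.~Regev and N.~Stephens-Davidowitz, \emph{An inequality for Gaussians on lattices}, SIAM J. Discrete Math. \textbf{31} (2017).

\bibitem{Sar} A.~D.~Sarkar, \emph{Subadditivity of analytic capacity}, arXiv:2612.12389.

\bibitem{Smi} S.~Smirnov, \emph{Towards conformal invariance of 2D lattice models}, Proceedings of the ICM (Madrid, 2006), Vol.~II.

\bibitem{Smith} E.~P.~Smith, \emph{The Garabedian function of an arbitrary compact set}, Pacific J. Math. \textbf{51} (1974).

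\bibitem{Sui} N.~Suita, \emph{On a metric induced by analytic capacity}, K\=odai Math. Sem. Rep. \textbf{25} (1973).

\bibitem{You} M.~Younsi, \emph{On the analytic and Cauchy capacities}, J. Anal. Math. \textbf{135} (2018).

\end{thebibliography}

\end{document}
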